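\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\NS}{\operatorname{NS}_{\R}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\te}{\tilde{e}}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{THM}{Theorem}

\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\begin{document}
\title[Nagata's conjecture for transcendental classes]
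{Nagata's conjecture for transcendental classes, K\"ahler cones and multipoint Newton-Okounkov bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Nagata-Biran conjecture, in every dimension and for arbitrary small multiplicities, for all K\"ahler classes outside the real N\'eron-Severi space. This includes every K\"ahler class on a non-projective compact K\"ahler manifold. On a projective manifold we prove it for all big classes outside that space. Namely, small multiplicities $t_1,\dots,t_N$ imposed at very general points lower the volume by exactly $\sum t_j^n$, until the volume reaches zero. Applications include the description of an open part of the K\"ahler cone of a very general blow-up, the maximality of multipoint Seshadri constants, and the fact that the corresponding multipoint Newton-Okounkov bodies are simplices. The proof rests on the Hodge inequality and uses no degeneration.
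\end{abstract}

\maketitle

\noindent{\it Key words:} K\"ahler cone, big class, volume, Nagata conjecture, Seshadri constant, Newton-Okounkov body, Hodge index theorem\\

\noindent{\it AMS subject classification:} 32J27, 14C20, 32U40

\tableofcontents

\section*{Introduction}
This paper is about the effect of multiple points on the volume of a cohomology class. Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\geq 2$.

First we recall the problem. Kaveh and Khovanskii \cite{KK} and Lazarsfeld and Musta\c{t}\u{a} \cite{LM} extended the Kushnirenko theorem to arbitrary varieties: the volume of a big line bundle is $n!$ times the volume of a convex body, its Newton-Okounkov body. The same holds for big classes $\alpha\in H^{1,1}(X,\R)$ \cite{DRWXZ}. Little can be said about the shape of these bodies in general. In contrast, the body which corresponds to a point of multiplicity $t$ is a simplex of volume $t^n/n!$. One would like to know whether a class can be cut, without loss, into such simplices.

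More precisely, let $\pi:\tX\to X$ be the blow-up of points $x_1,\dots,x_N$, with exceptional divisors $E_1,\dots,E_N$. Suppose that the points are {\it very general}, that is, $(x_1,\dots,x_N)$ avoids a certain countable union of proper analytic subsets of $X^N$. The question is whether
\begin{equation}\label{eq-main}
\vol\Big(\pi^*\alpha-\sum_{j=1}^N t_jE_j\Big)=\max\Big\{\vol(\alpha)-\sum_{j=1}^N t_j^n,\ 0\Big\}.
\end{equation}
For the class of a line in $\PP^2$, with $N\geq 9$ and equal $t_j$, this is the non-strict form of Nagata's conjecture \cite{Nagata}. For an ample line bundle, with $N$ large and equal $t_j$, it is the Nagata-Biran (or Nagata-Biran-Szemberg) conjecture, which was motivated by Biran's theorem on symplectic packings \cite{Biran}. K\"uchle \cite{Kuchle} proved the latter up to an error which tends to zero as $N$ grows.

Both conjectures were recently proved by OpenAI \cite{OAIa, OAIb, OAIc}. As Ito \cite{Ito} explains, the proof for an ample line bundle passes through a chain of Newton-Okounkov bodies. The first body in the chain is a simplex, obtained by intersecting divisors in a very ample multiple of the bundle. This starting point is not available for a K\"ahler class, since $X$ may have no divisors at all. Nor is it available for a general big class. In the K\"ahler setting, Entov and Verbitsky \cite[Theorem 8.6]{EV} settled the question for K\"ahler classes on the Campana simple manifolds. On these, no proper subvariety of positive dimension passes through a very general point.

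Now we describe our results, which put no restriction on the subvarieties of $X$. Let $\NS(X)\subset H^{1,1}(X,\R)$ be the real span of the rational $(1,1)$-classes.

\begin{THM}\label{THM-volume}
Let $\alpha\in H^{1,1}(X,\R)\setminus\NS(X)$. Assume either that $\alpha$ is K\"ahler, or that $X$ is projective and $\alpha$ is big. Then there is $\tau>0$ such that the formula \eqref{eq-main} holds for every $N$, for very general points $x_1,\dots,x_N$, and for all $t_1,\dots,t_N\in[0,\tau]$.
\end{THM}

The multiplicities need not be equal, and $\tau$ does not depend on their number. If $X$ is not projective then, by Kodaira's embedding theorem, no K\"ahler class lies in $\NS(X)$. In this case the theorem applies to all K\"ahler classes. For a K\"ahler class we prove more:

\begin{THM}\label{THM-Kahler}
Let $\alpha\notin\NS(X)$ be a K\"ahler class. There is $\tau>0$ such that for every $N$, for very general points and for all $t_j\in(0,\tau]$, the class $\pi^*\alpha-\sum t_jE_j$ is K\"ahler if and only if $\sum t_j^n<\alpha^n$. In particular, for $N\geq\alpha^n/\tau^n$ the Seshadri constant of $\alpha$ at $N$ very general points is equal to $(\alpha^n/N)^{1/n}$.
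\end{THM}

An explicit value of $\tau$ is given in Theorem \ref{th-comparison}.

Next we return to convex bodies. Following Trusiani's construction for line bundles \cite{Trusiani}, we attach to $\alpha$ and to the weighted points $(x_j,t_j)$ one set $\Delta_j\subset\R^n$ for each point (Definition \ref{def-bodies}).

\begin{THM}\label{THM-bodies}
Let $\alpha$ be as in Theorem \ref{THM-volume}, and let the points be very general. If the $t_j>0$ are small enough and $\sum t_j^n=\vol(\alpha)$, then every multipoint Newton-Okounkov body $\Delta_j$ is the simplex $\{u\in\R^n_{\geq0}\mid u_1+\dots+u_n\leq t_j\}$.
\end{THM}

Let us explain the proof of Theorem \ref{THM-Kahler}. Put $Z=\sum t_jE_j$. If the theorem fails, then after shrinking the $t_j$ the class $P=\pi^*\alpha-Z$ is nef and big, and it has degree zero on some subvariety $V$. Two opposite constraints act on the normal bundle of $V$. It has many sections, because $V$ moves when the points move. It has a quotient of small degree, because every K\"ahler current in $P$ is singular along $V$. From the determinant of this quotient we build a nef class $R$ on $V$ which is close to a multiple of an {\it integral} class. The Hodge inequality shows that the curve class $\gamma=R^{\dim V-1}$ satisfies $\alpha\cdot\gamma\approx Z\cdot\gamma$.

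On the other hand, since $\alpha\notin\NS(X)$, there is a class $\alpha+\sigma$ of larger volume which has the same intersection numbers as $\alpha$ with all rational Hodge classes of degree $2n-2$. An approximate form of \eqref{eq-main} for $\alpha+\sigma$ shows that $\alpha\cdot\gamma$ exceeds $Z\cdot\gamma$ by a definite factor. This is a contradiction.

Differentiation with respect to a general point is due to Ein and Lazarsfeld \cite{EL} and Xu \cite{Xu} on surfaces, and to Ein, K\"uchle and Lazarsfeld \cite{EKL} in higher dimensions. Our approximate statement (Proposition \ref{prop-approx}) is a K\"ahler version of K\"uchle's theorem. The new step is the construction of $\gamma$ from a subvariety of arbitrary dimension (Sections \ref{subsec-nef} and \ref{subsec-comparison}).

We should point out what is not proved here. The method gives no exact statement for classes in $\NS(X)$. So it does not reprove \cite{OAIa, OAIb, OAIc}, and it does not decide \eqref{eq-main} for big line bundles or for the graded algebras of \cite{KK}.

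\section{Part I: Subvarieties through very general points}
In this part we study the normal bundle of a subvariety which passes through some of the very general points. We first construct sections of this bundle. Then we relate it to the currents which are singular along the subvariety.

\subsection{Positive classes and their volumes}
In this section we fix the notation and state the known results that we use.

A {\it class} is an element of $H^{1,1}(\cdot,\R)$. We denote a class and its pull-backs by the same letter. A {\it modification} is a composition of blow-ups with smooth centers. A class is {\it nef} if it is a limit of K\"ahler classes, {\it pseudo-effective} if it contains a closed positive current, and {\it big} if it contains a K\"ahler current. We write $\xi\preceq\xi'$ if $\xi'-\xi$ is pseudo-effective. The intersection number of one pseudo-effective class with $n-1$ nef classes is non-negative. Hence intersection numbers of nef classes are monotone with respect to $\preceq$.

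We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A current has {\it analytic singularities} if its local potentials have the form $c\log\sum_a|g_a|^2+O(1)$, with a constant $c>0$ and finitely many holomorphic functions $g_a$. Every big class contains a K\"ahler current with analytic singularities \cite{Demailly}.

\begin{Th}[Demailly-P\u{a}un \cite{DP}]\label{th-DP}
Below $V$ runs over the irreducible subvarieties of $X$ of dimension $k>0$.
1) A nef class $\xi$ with $\xi^k\cdot V>0$ for all $V$ is K\"ahler.
2) A nef class $\xi$ with $\xi^n>0$ is big.
3) A class $\xi$ is nef if and only if $\xi\cdot\eta^{k-1}\cdot V\geq0$ for all $V$ and all K\"ahler classes $\eta$.
\end{Th}

\begin{Th}[Hodge inequality, see \cite{DN}]\label{th-Hodge}
For nef classes $\eta_1,\dots,\eta_{n-2}$, the form $q(\xi,\xi')=\xi\cdot\xi'\cdot\eta_1\cdots\eta_{n-2}$ has at most one positive eigenvalue. In particular, for nef classes $\xi,\eta$ the sequence $\xi^i\cdot\eta^{n-i}$ is log-concave, and $(\xi\cdot\eta^{n-1})^n\geq\xi^n(\eta^n)^{n-1}$.
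\end{Th}

The {\it volume} $\vol(\xi)$ of a class was defined by Boucksom \cite{Boucksom}. It is continuous, monotone with respect to $\preceq$, and invariant under pull-back by modifications. It is positive on big classes, vanishes on all other classes, and equals $\xi^n$ when $\xi$ is nef.

\begin{Th}[Fujita approximation \cite{Boucksom}]\label{th-Fujita}
Let $\alpha$ be big and $\delta>0$. On some modification of $X$ we can write $\alpha=\omega+[G]$, where $G$ is an effective real divisor and $\omega$ is a K\"ahler class with $\omega^n>\vol(\alpha)-\delta$.
\end{Th}

We call such a class $\omega$ an {\it approximant} of $\alpha$. The last two theorems imply that $\vol^{1/n}$ is concave on the big cone, and that for $\xi$ big and $\eta$ nef
\begin{equation}\label{eq-KT}
(\xi\cdot\eta^{n-1})^n\geq\vol(\xi)\,(\eta^n)^{n-1}.
\end{equation}

\begin{Th}[Morse inequality]\label{th-Morse}
For nef classes $\xi,\eta$ we have $\vol(\xi-\eta)\geq\xi^n-n\,\xi^{n-1}\cdot\eta$.
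\end{Th}

Popovici \cite{Popovici} proved that $\xi-\eta$ is big when the right side is positive. The full inequality is due to Witt Nystr\"om \cite{WN} for projective $X$ and to Tosatti \cite[Theorem 1.1]{Tosatti} in general. The first two of these results suffice for Theorems \ref{THM-volume} and \ref{THM-Kahler}.

\begin{Lem}\label{lem-Morse}
Let $\kappa$ be nef, and let $\xi,a,b$ be nef classes, each of them $\preceq2\kappa$.
1) If $\xi^n>0$ and $A\geq 2^nn\,\kappa^n/\xi^n$, then $\kappa\preceq A\xi$.
2) With $C=4^nn\,\kappa^n$ we have, for $0\leq s\leq1$,
$$\vol(\xi+s(a-b))\geq\xi^n+ns\,\xi^{n-1}\cdot(a-b)-Cs^2.$$
\end{Lem}
\begin{proof}
1) We have $\xi^{n-1}\cdot\kappa\leq2^{n-1}\kappa^n$, so $A\xi-\kappa$ is big by Theorem \ref{th-Morse}. 2) Apply Theorem \ref{th-Morse} to $\xi+sa$ and $sb$, and expand. Every intersection number of $\xi,a,b$ lies between $0$ and $2^n\kappa^n$.
\end{proof}

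\begin{Lem}\label{lem-restrict}
Let $\xi$ be pseudo-effective. There is a countable union $\Sigma\subset X$ of proper analytic subsets with the following property. If $e:Y\to X$ is a holomorphic map from a connected compact K\"ahler manifold and $e(Y)\not\subset\Sigma$, then $e^*\xi$ is pseudo-effective.
\end{Lem}
\begin{proof}
Fix a K\"ahler class $\eta$. For each $m\geq1$ choose a K\"ahler current with analytic singularities in $\xi+\eta/m$, and let $\Sigma$ be the union of their polar sets. These currents can be pulled back to $Y$, and the pseudo-effective cone of $Y$ is closed.
\end{proof}

Finally we need a consequence of the Uhlenbeck-Yau method. Let $\mathcal{E}$ be a holomorphic vector bundle on a compact K\"ahler manifold $(Y,\eta)$ of dimension $k$. Its {\it minimal slope} $\mu_{\min}(\mathcal{E})$ is the minimum of $c_1(Q)\cdot\eta^{k-1}/\operatorname{rank}Q$ over the non-zero torsion-free quotient sheaves $Q$ of $\mathcal{E}$. It is attained by the last quotient in the Harder-Narasimhan filtration.

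\begin{Th}[{\cite[Theorem 1.5]{LZZ}}]\label{th-LZZ}
For every $\mu<\mu_{\min}(\mathcal{E})$ there is a smooth Hermitian metric on $\mathcal{E}$ whose curvature $\Theta=\frac{i}{2\pi}F$ satisfies
$$\Theta\wedge\eta^{k-1}\geq\mu\,\frac{\eta^k}{\int_Y\eta^k}\,\mathrm{Id}.$$
\end{Th}

\subsection{Moving the points}
In this section we construct the normal vector fields which record how a subvariety follows the points.

\begin{Def}\label{def-good}
Let $x_1,\dots,x_N\in X$ be distinct points and $V\subset X$ an irreducible subvariety of dimension $k$, where $0<k<n$. A {\it good resolution} of $V$ is a connected compact K\"ahler manifold $Y$ with a bimeromorphic holomorphic map $e:Y\to V$ such that:
\begin{enumerate}
\item The ideal of $x_j$ pulls back to $\cO_Y(-D_j)$ for an effective, possibly zero, divisor $D_j$. We put $D=\sum D_j$.
\item There is a quotient vector bundle $e^*T_X\to\cN$ whose kernel at a general point is $de(T_Y)$.
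\item For every $j$ there are sections $s_{j,w}\in H^0(Y,\cN(D_j-D))$, linear in $w\in T_{x_j}X$, whose value at any point $y\in D_j$ is the image of $w$ in $\cN_y$.
\end{enumerate}
\end{Def}

The divisors $D_j$ are disjoint, so $\cN(D_j-D)=\cN$ near $D_j$ and condition (3) makes sense. It implies that {\it the sections $s_{j,w}$ generate $\cN$ at every point of $D_j$}. Any modification of a good resolution is again a good resolution.

\begin{Prop}\label{prop-good}
If $x=(x_1,\dots,x_N)$ is very general, then every $V$ has a good resolution.
\end{Prop}
\begin{proof}
The space of compact $k$-cycles in $X$ has countably many irreducible components $\mathcal{C}$, and they are compact \cite{Fujiki}. Let $S\subset\mathcal{C}\times X^N$ be an irreducible closed analytic subset. If $S\to X^N$ is not surjective, we remove its image from $X^N$. If it is surjective, we will find a dense Zariski open subset $S^\circ\subset S$ such that the conclusion holds for all pairs $(V,x)\in S^\circ$ with $V$ reduced and irreducible. We start with $S=\mathcal{C}\times X^N$ and repeat the procedure for the components of $S\setminus S^\circ$. For each $\mathcal{C}$ it stops after finitely many steps, which proves the proposition.

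So let $S\to X^N$ be surjective, and write $x_j(b)$ for the points corresponding to $b\in S$. Consider the support of the universal cycle in $S\times X$, and take its components which dominate $S$. By Hironaka's theorem they have a projective resolution $\mathcal{Y}$ on which the ideals of the graphs of the maps $x_j(b)$ become the ideals of divisors $\mathcal{D}_j$, whose sum has simple normal crossing support. Let $f:\mathcal{Y}\to X$ be the natural map. By generic smoothness there is a dense Zariski open set $S^\circ$, contained in the smooth locus of $S$, over which the following holds. The points $x_j(b)$ are distinct, the map $S\to X^N$ is a submersion, the manifold $\mathcal{Y}$ and all the strata of $\sum\mathcal{D}_j$ are submersive over $S$, and the fiber $Y_b$ maps bimeromorphically to the support of the cycle. This fiber is projective over a subvariety of $X$, and hence it is K\"ahler.

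Fix $b\in S^\circ$, and put $Y=Y_b$ and $e=f|_Y$. Near any point of $Y$ there are coordinates $(z,b)$ on $\mathcal{Y}$ in which each $\mathcal{D}_i$ is given by a monomial $z^{a_i}$. For $u\in T_bS$ the derivative $\partial_uf$ is a local section of $e^*T_X$. A change of the coordinates changes it by a section of $de(T_Y)$. So these derivatives define a global section of $e^*T_X/de(T_Y)$. Near a point of $\mathcal{D}_i$ we have, in a chart of $X$,
$$f(z,b)=x_i(b)+z^{a_i}g(z,b),\qquad\text{and hence}\qquad\partial_uf\equiv\partial_ux_i\pmod{z^{a_i}}.$$
Given $j$ and $w$, choose $u$, linearly in $w$, so that $\partial_ux_j=w$ and $\partial_ux_i=0$ for $i\neq j$. Finally pass to a modification of $Y$ on which the generic subbundle $de(T_Y)$ extends to a subbundle of $e^*T_X$, and let $\cN$ be the quotient. The images of the above sections in $\cN$ satisfy (3).
\end{proof}

\subsection{The leading term of a current along a subvariety}
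In this section we show that a positive current which is singular along $V$ defines a homogeneous weight on the normal bundle. We then draw two conclusions from this.

Fix a good resolution $Y$ of $V$, and let $\tV\subset\tX$ be the strict transform of $V$. The map $e$ lifts to $\te:Y\to\tX$, and $\te^*E_j=D_j$. Let $\xi$ be a class on $\tX$ with a smooth representative $\theta$, and let $T=\theta+dd^c\varphi$ be a positive current with analytic singularities. Denote by $\lambda\geq0$ the Lelong number of $T$ at a general point of $\tV$.

\begin{Prop}\label{prop-leading}
There is a quasi-plurisubharmonic function $\Phi\not\equiv-\infty$ on the total space of the bundle $\cN(-D)$ such that $\theta+dd^c\Phi\geq0$ and
$$\Phi(y,a\zeta)=\Phi(y,\zeta)+\lambda\log|a|^2\qquad\text{for all }a\in\C^*.$$
\end{Prop}
\begin{proof}
We first construct the function on $\te^*T_{\tX}$. Take a chart of $\tX$ in which $\varphi=c\log\sum|g_a|^2+O(1)$. Then $\lambda=c\nu$, where $\nu$ is the least order of vanishing of the $g_a$ along $\tV$. For $\zeta\in\C^n$ and small $s\in\C^*$ put
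$$\Psi(y,\zeta,s)=\varphi(\te(y)+s\zeta)-\lambda\log|s|^2=c\log\sum_a\big|s^{-\nu}g_a(\te(y)+s\zeta)\big|^2+O(1).$$
The functions $s^{-\nu}g_a(\te(y)+s\zeta)$ are holomorphic across $s=0$, and not all of them vanish identically there. Therefore $\Psi$ extends across $s=0$ as a function which is plurisubharmonic with respect to the pull-back of $\theta$, and $\Phi(y,\zeta)=\Psi(y,\zeta,0)$ is not identically $-\infty$.

Two quasi-plurisubharmonic functions which agree for $s\neq0$ agree everywhere. We use this three times. First, $\Psi(y,a\zeta,s)=\Psi(y,\zeta,as)+\lambda\log|a|^2$, which gives the homogeneity. Second, let $\chi$ be the transition map to another chart, and $\Psi'$ the function built in that chart. Then
$$\Psi(y,\zeta,s)=\Psi'\Big(y,\ \frac{\chi(\te(y)+s\zeta)-\chi(\te(y))}{s},\ s\Big).$$
Putting $s=0$ we see that $\Phi$ is well defined on $\te^*T_{\tX}$. Third, let $y\mapsto y_s$ be the flow of a local holomorphic vector field $v$ on $Y$. Then
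$$\Psi(y_s,\zeta,s)=\Psi\Big(y,\ \zeta+\frac{\te(y_s)-\te(y)}{s},\ s\Big),$$
and hence $\Phi(y,\zeta)=\Phi(y,\zeta+d\te(v))$.

A local vector field on $X$, multiplied by a local equation of $\sum E_j$, is a holomorphic vector field on $\tX$. This gives a map of bundles $e^*T_X(-D)\to\te^*T_{\tX}$ which is an isomorphism outside $D$. Pull $\Phi$ back by this map. The result is invariant under translations by the kernel of $e^*T_X(-D)\to\cN(-D)$ over a dense Zariski open subset of $Y$, and therefore everywhere. So it descends to $\cN(-D)$.
\end{proof}

\begin{Cor}\label{cor-diff}
If $D_j\neq0$, then the class $\xi+\lambda D_j$ is pseudo-effective on $Y$.
\end{Cor}
\begin{proof}
The $s_{j,w}$ are meromorphic sections of $\cN(-D)$ with poles bounded by $D_j$, and they span this bundle at a general point. So for some $w$ the function $\psi(y)=\Phi(y,s_{j,w}(y))$ is not identically $-\infty$. If $h$ is a local equation of $D_j$, then $\psi+\lambda\log|h|^2=\Phi(y,h\,s_{j,w}(y))$ is $\theta$-plurisubharmonic. Thus $\theta+dd^c\psi+\lambda[D_j]\geq0$.
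\end{proof}

\begin{Cor}\label{cor-slope}
Suppose that $\lambda>0$. For every K\"ahler class $\eta$ on $Y$ there is a torsion-free quotient $Q$ of $\cN$, of some rank $r\geq1$, such that
$$(c_1(Q)-rD)\cdot\eta^{k-1}\leq\frac{r}{\lambda}\,\xi\cdot\eta^{k-1}.$$
\end{Cor}
\begin{proof}
We have to show that $\lambda\mu\leq\xi\cdot\eta^{k-1}$ for every $\mu<\mu_{\min}(\cN(-D))$. Choose a K\"ahler form in $\eta$, denoted by the same letter, and equip $\cN(-D)$ with the metric from Theorem \ref{th-LZZ}. Replace the pull-back of $\theta$ by $\theta+dd^cf$, and $\Phi$ by $\Phi-f$, for a suitable smooth function $f$ on $Y$. In this way we can assume that $\theta\wedge\eta^{k-1}=(\xi\cdot\eta^{k-1})\,\eta^k/\int_Y\eta^k$.

The function $\Phi(y,\zeta)-\lambda\log|\zeta|^2$ is upper semicontinuous on the compact manifold of lines in $\cN(-D)$. Let $(y_0,\zeta_0)$, with $|\zeta_0|=1$, be a point of maximum. Extend $\zeta_0$ to a local holomorphic section $\zeta(y)$ whose covariant derivative vanishes at $y_0$. Up to a constant, the smooth function $\lambda\log|\zeta(y)|^2$ touches the $\theta$-plurisubharmonic function $\Phi(y,\zeta(y))$ from above at $y_0$. By the sub-mean value inequality, at $y_0$ we have
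$$0\leq\theta+\lambda\,dd^c\log|\zeta|^2=\theta-\lambda\langle\Theta\zeta_0,\zeta_0\rangle.$$
It remains to multiply by $\eta^{k-1}$.
\end{proof}

\section{Part II: Null subvarieties and the Hodge inequality}
In this part we study the subvarieties which prevent a class on $\tX$ from being K\"ahler. The main result is the comparison theorem (Theorem \ref{th-comparison}). All the theorems of the introduction will be deduced from it.

\subsection{Null subvarieties}\label{subsec-null}
Let $\omega$ be a K\"ahler class on $X$. For positive numbers $t_j$ put
$$Z=\sum t_jE_j,\qquad P=\omega-Z.$$
Suppose that $\sum t_j^n<\omega^n$ and that $P$ is not K\"ahler. The class $\omega-sZ$ is K\"ahler for small $s>0$. Multiplying all the $t_j$ by a common factor $s\leq1$, we can therefore assume that $P$ is nef but not K\"ahler. Since $P^n>0$, Theorem \ref{th-DP} shows that $P$ is big, and that there is an irreducible subvariety $\tV$ of dimension $k$, where $0<k<n$, with $P^k\cdot\tV=0$. It is not contained in any $E_j$, because $P$ is K\"ahler on $E_j$. So it is the strict transform of a subvariety $V\subset X$. We call $V$ a {\it null subvariety}. Whenever we speak of a null subvariety, it is understood that $P$ is nef and big.

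Let $Y$ be a good resolution of $V$. {\it In this part, all products of $k$ classes are computed on $Y$.} Put $J=\{j\mid x_j\in V\}$ and $m_j=D_j\cdot(-D_j)^{k-1}$. For $j\in J$ the number $m_j$ is the degree of $\tV\cap E_j$ in $E_j=\PP^{n-1}$, so it is positive. Classes which come from $X$ restrict to zero on $D_j$. Therefore
\begin{equation}\label{eq-null}
D_j\cdot P^{k-1}=m_jt_j^{k-1},\qquad \omega\cdot P^{k-1}=\omega^k=\sum_{j\in J}m_jt_j^k=Z\cdot P^{k-1}.
\end{equation}
In particular, $J$ is not empty.

\begin{Def}
A nef class $\kappa$ on $X$ is a {\it unit class} if, for all $x$ outside a proper analytic subset, the class $\kappa-E_x$ is nef on the blow-up of $X$ at $x$.
\end{Def}

Every sufficiently large multiple of a K\"ahler class is a unit class. To see this, cut off the function $\log|z-x|^2$ in the charts of a finite atlas: its $dd^c$ is bounded below uniformly in $x$. The pull-back of a unit class to a modification is a unit class.

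\subsection{An approximate form of Nagata's conjecture}
In this section we prove a K\"ahler version of K\"uchle's theorem \cite{Kuchle}, with unequal multiplicities.

\begin{Prop}\label{prop-approx}
Let $\omega$ be a K\"ahler class and $\kappa$ a unit class with $\kappa\preceq A\omega$, and let $0<\tau\leq1/A$. For very general points, the class $\omega-\sum t_jE_j$ is K\"ahler whenever $0<t_j\leq\tau$ and
$$\sum t_j^n<(1-nA\tau)\,\omega^n.$$
\end{Prop}
\begin{proof}
Suppose not. After shrinking the $t_j$ we have a null subvariety $V$. It has a good resolution $Y$ by Proposition \ref{prop-good}.

First we show that $V$ contains many of the points. On $Y$ the classes $\kappa-D_j$ are nef, and $\kappa\preceq A\omega$ by Lemma \ref{lem-restrict}. Hence for $j\in J$
$$m_j\leq\kappa^k\leq A^k\omega^k\leq(A\tau)^k\sum_{i\in J}m_i.$$
Summing over $j$ we get $1/|J|\leq(A\tau)^k\leq A\tau$.

Now choose $s$ with $A\tau<s<P^n/(n\omega^n)$. Since $P^{n-1}\cdot\omega=\omega^n$, the class $P-s\omega$ is big by Theorem \ref{th-Morse}. Take a K\"ahler current with analytic singularities in this class and remove its divisorial parts along the $E_i$. We obtain a positive current $T$ with analytic singularities in a class
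$$\xi=P-s\omega-\sum b_iE_i,\qquad b_i\geq0,$$
which can be restricted to every $E_i$. Let $\lambda$ be its generic Lelong number along $\tV$, and let $j\in J$. The restriction of $T$ to $E_j=\PP^{n-1}$ has degree $t_j+b_j$, and its Lelong numbers at the points of $\tV\cap E_j$ are at least $\lambda$. So $\lambda\leq t_j+b_j$. By Corollary \ref{cor-diff} and \eqref{eq-null},
$$0\leq(\xi+\lambda D_j)\cdot P^{k-1}\leq-s\sum_{i\in J}m_it_i^k+(\lambda-b_j)m_jt_j^{k-1}\leq-s\sum_{i\in J}m_it_i^k+m_jt_j^k.$$
Summing over $j\in J$ gives $s\leq1/|J|\leq A\tau$, a contradiction.
\end{proof}

\subsection{A nef class on a null subvariety}\label{subsec-nef}
In this section we find a line bundle on a null subvariety which has small degree with respect to $P$, is positive over the points $x_j$, and is nef up to a bounded error.

\begin{Th}\label{th-nef}
Let $\kappa$ be a unit class, let the points be very general, and let $V$ be a null subvariety. For every $\delta>0$ there are a good resolution $Y$ of $V$ and the class $B$ of a holomorphic line bundle on $Y$ such that:
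\begin{enumerate}
\item The class $B+n\kappa$ is nef.
\item For $j\in J$, the restriction of $B+D_j$ to $D_j$ is the class of a globally generated line bundle.
\item $B\cdot P^{k-1}\leq\delta$.
\end{enumerate}
\end{Th}
\begin{proof}
Start with any good resolution $Y$. Let $T$ be a K\"ahler current with analytic singularities in $P$. Its generic Lelong number $\lambda$ along $\tV$ is positive. Indeed, otherwise $T$ could be pulled back to $Y$, so on $Y$ the class $P$ would dominate the pull-back of a K\"ahler class of $\tX$. This would give $P^k>0$.

Fix a K\"ahler class $\eta_0$ on $Y$ and apply Corollary \ref{cor-slope} to $\eta=P+\varepsilon\eta_0$. We obtain a quotient $Q$ of $\cN$ of rank $r\leq n$. The class $c_1(Q)$ is effective, because $\cN$ is generically generated by its sections. Hence $c_1(Q)\cdot P^{k-1}\leq c_1(Q)\cdot\eta^{k-1}$, and
$$(c_1(Q)-rD)\cdot P^{k-1}\leq\frac{n}{\lambda}\,P\cdot\eta^{k-1}+n\,D\cdot(\eta^{k-1}-P^{k-1}).$$
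Since $P^k=0$, the right side tends to zero with $\varepsilon$. Fix $\varepsilon$ so that it is at most $\delta$.

The map $\Lambda^r\cN\to\det Q$ is surjective outside a subset of codimension at least two. After a modification of $Y$ its image is a line bundle $L$, which differs from the pull-back of $\det Q$ by an exceptional divisor. Thus $L$ is a quotient of $\Lambda^r\cN$, and
\begin{equation}\label{eq-L}
(c_1(L)-rD)\cdot P^{k-1}\leq\delta.
\end{equation}

For $j\in J$ put $L_j=L(rD_j-rD)$. The products $s_{j,w_1}\wedge\dots\wedge s_{j,w_r}$ give sections of $L_j$ which have no common zero on $D_j$. Let $\mathfrak{b}_j$ be their base ideal. After one more modification we have $\mathfrak{b}_j=\cO_Y(-F_j)$ and $\sum_{j\in J}\mathfrak{b}_j=\cO_Y(-F)$ for effective divisors $F_j$ and $F$. The divisors $F_j-F$ are effective and have no common point. The divisor $F$ does not meet $D$, because $F_j$ does not meet $D_j$. We put
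$$B=c_1(L)-rD-F.$$

Property (3) follows from \eqref{eq-L}. The restriction of $B+D_j$ to $D_j$ is the class of $L_j\otimes\cO(-D_j)^{\otimes(r-1)}$. On $D_j$ the bundle $\cO(-D_j)$ is the pull-back of $\cO(1)$ from $E_j$, and this gives (2). To prove (1), write for each $j\in J$
$$B+n\kappa=\big(c_1(L_j)-F_j\big)+\big(n\kappa-rD_j\big)+(F_j-F).$$
The first summand is the class of a globally generated line bundle. The second is nef, since $\kappa$ is a unit class. For any irreducible subvariety of $Y$ we can choose $j$ so that $F_j-F$ does not contain it. Now (1) follows from Theorem \ref{th-DP}(3).
\end{proof}

\subsection{The comparison theorem}\label{subsec-comparison}
In this section we show that null subvarieties do not exist when the volume of $\omega$ can be increased without changing its intersection numbers with rational Hodge classes.

Let $\cH(X)=H^{n-1,n-1}(X)\cap H^{2n-2}(X,\Q)$, and let $\cH^\perp(X)\subset H^{1,1}(X,\R)$ be its annihilator. Push-forward preserves rational Hodge classes. So the pull-back of a class in $\cH^\perp(X)$ to a modification $X'$ lies in $\cH^\perp(X')$.

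\begin{Th}[Comparison theorem]\label{th-comparison}
Let $\omega$ be a K\"ahler class and let $\sigma\in\cH^\perp(X)$. Assume that
$$\vol(\omega+\sigma)>(1+c)^n\omega^n$$
for some $0<c\leq1$. Let $\kappa$ be a unit class with $\omega\preceq\kappa$ and $\pm\sigma\preceq\kappa$. Take $A\geq2^nn\,\kappa^n/\omega^n$ and put
$$\tau=\frac{c}{4^{n+2}\,n\,A^2}.$$
Then for every $N$ and for very general points, the class $\omega-\sum t_jE_j$ is K\"ahler whenever $0<t_j\leq\tau$ and $\sum t_j^n<\omega^n$.
\end{Th}

We will need a simple lemma. It is a known form of the reverse Khovanskii-Teissier inequality (compare with \cite{LX}).

\begin{Lem}\label{lem-reverse}
Let $q$ be a form as in Theorem \ref{th-Hodge}. For nef classes $x,y,z$ we have
$$q(x,x)\,q(y,z)\leq2\,q(x,y)\,q(x,z).$$
\end{Lem}
\begin{proof}
We can assume that $q(x,x)=1$. Write $y=ax+y'$ and $z=bx+z'$ with $y',z'$ orthogonal to $x$. The form $-q$ is positive semidefinite on $x^\perp$. From $q(y,y)\geq0$ and $q(z,z)\geq0$ we get $-q(y',y')\leq a^2$ and $-q(z',z')\leq b^2$. By the Cauchy-Schwarz inequality, $q(y,z)=ab+q(y',z')\leq2ab$.
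\end{proof}

\begin{proof}[Proof of Theorem \ref{th-comparison}]
Choose an approximant $\beta$ of $\omega+\sigma$, on a modification $X'$, with $\beta^n>(1+c)^n\omega^n$. We have $\beta\preceq2\kappa$ and $A\geq1$. By Lemma \ref{lem-Morse}(1), $\kappa\preceq A\omega$ and $\kappa\preceq A\beta$. We take the points very general, and in particular in the locus over which $X'\to X$ is an isomorphism.

Suppose that the statement fails. After shrinking the $t_j$ we have a null subvariety $V$. Apply Theorem \ref{th-nef} with $\delta=A\,\omega\cdot P^{k-1}$. After a further modification we can assume that $Y$ maps to $X'$. Since $V$ contains one of the very general points, Lemma \ref{lem-restrict} shows that the relations
$$\kappa\preceq A\omega,\qquad\pm\sigma\preceq\kappa,\qquad\beta\preceq\omega+\sigma$$
remain valid on $Y$. Put
$$R=\tau(B+n\kappa),\qquad\gamma=R^{k-1},\qquad w=Z\cdot\gamma,\qquad\vartheta=4^n(n+1)A\tau.$$
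The class $R$ is nef, and $\vartheta\leq c/(8A)$. We estimate the degrees of $\omega$, $\sigma$ and $\beta$ on $\gamma$ in turn.

\medskip
{\it 1) The degree of $\omega$.} For $0\leq l\leq k-1$ put
$$u_l=R^l\cdot P^{k-l},\qquad w_l=Z\cdot R^l\cdot P^{k-1-l}.$$
Then $u_0=0$, $w_0=\omega\cdot P^{k-1}>0$ and $w_{k-1}=w$. On $D_j$ we have $P=t_j(-D_j)$ and
$$R-P=\tau(B+D_j)+(\tau-t_j)(-D_j).$$
Both are non-negative combinations of classes of globally generated line bundles. It follows that $w_0\leq w_1\leq\dots\leq w_{k-1}$.

We claim that $u_l\leq\vartheta w$ for $0\leq l\leq k-1$. For $l\geq1$ put $\rho_l=u_l/w_{l-1}$. By Theorem \ref{th-nef}(3) and the relation $\kappa\preceq A\omega$, we have $\rho_1\leq(n+1)A\tau$. For $1\leq l\leq k-2$ apply Lemma \ref{lem-reverse} on $Y$ to the form defined by $R^{l-1}P^{k-l-1}$, with $x=R$, $y=P$ and $z=\omega=P+Z$. It gives
$$u_{l+1}(u_{l-1}+w_{l-1})\leq2u_l(u_l+w_l),\qquad\text{and hence}\qquad\rho_{l+1}\leq2\rho_l(1+\rho_l).$$
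By induction $\rho_l\leq4^{l-1}(n+1)A\tau\leq\vartheta\leq1$, which proves the claim. In particular
\begin{equation}\label{eq-omega}
\omega\cdot\gamma=u_{k-1}+w\leq(1+\vartheta)w.
\end{equation}
Also, since $\omega\cdot Z=0$, for $0\leq l\leq k-1$ we have
\begin{equation}\label{eq-mixed}
\omega^{k-l}\cdot R^l=\omega\cdot P^{k-1-l}\cdot R^l=u_l+w_l\leq2w.
\end{equation}

\medskip
{\it 2) The degree of $\sigma$.} The class $e_*(B^{k-1})$ belongs to $\cH(X)$. Hence
$$\sigma\cdot(R-n\tau\kappa)^{k-1}=\tau^{k-1}\sigma\cdot B^{k-1}=0.$$
We expand the left side. By \eqref{eq-mixed},
$$|\sigma\cdot\kappa^i\cdot R^{k-1-i}|\leq\kappa^{i+1}\cdot R^{k-1-i}\leq2A^{i+1}w.$$
Since $nA\tau\leq1$, we obtain
\begin{equation}\label{eq-sigma}
|\sigma\cdot\gamma|\leq2Aw\big((1+nA\tau)^{k-1}-1\big)\leq2^knA^2\tau\,w\leq A\vartheta w.
\end{equation}

\medskip
{\it 3) The degree of $\beta$.} The numbers $(1+c/2)t_j$ do not exceed $2\tau$. The sum of their $n$-th powers is less than
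$$\Big(\frac{1+c/2}{1+c}\Big)^n\beta^n\leq\Big(1-\frac c4\Big)\beta^n\leq(1-2nA\tau)\,\beta^n.$$
By Proposition \ref{prop-approx}, the class $\beta-(1+c/2)Z$ is K\"ahler on the blow-up of $X'$ at the points. So it is nef on $Y$, and $\beta\cdot\gamma\geq(1+c/2)w$.

\medskip
Combining this with \eqref{eq-omega} and \eqref{eq-sigma} we get
$$(1+c/2)\,w\leq\beta\cdot\gamma\leq(\omega+\sigma)\cdot\gamma\leq(1+2A\vartheta)\,w\leq(1+c/4)\,w.$$
This is impossible, because $w>0$.
\end{proof}

\section{Part III: Applications to K\"ahler cones, volumes and convex bodies}
In this part we find classes to which the comparison theorem applies, and we prove the theorems stated in the introduction.

\subsection{Strictly transcendental classes}
In this section we introduce the natural hypothesis for our method and verify it in two cases.

\begin{Def}
A big class $\alpha$ is {\it strictly transcendental} if there is $\sigma\in\cH^\perp(X)$ with $\vol(\alpha+\sigma)>\vol(\alpha)$.
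\end{Def}

The next proof is the infinitesimal form of a standard argument with the Mumford-Tate group.

\begin{Prop}\label{prop-Kahler-tr}
Every K\"ahler class $\alpha\notin\NS(X)$ is strictly transcendental.
\end{Prop}
\begin{proof}
Suppose that $\alpha$ is not strictly transcendental. For $\sigma\in\cH^\perp(X)$ and small $s$ we have $\vol(\alpha+s\sigma)=(\alpha+s\sigma)^n$, so $\alpha^{n-1}\cdot\sigma=0$. By Poincar\'e duality $\alpha^{n-1}\in\cH(X)\otimes\R$.

Let $\mathfrak{g}$ be the $\Q$-vector space of degree-preserving derivations of the ring $H^*(X,\Q)$ which vanish on $\cH(X)$. For $g\in\mathfrak{g}$ we have $0=g(\alpha^{n-1})=(n-1)\,\alpha^{n-2}\cdot g(\alpha)$. By the hard Lefschetz theorem $g(\alpha)=0$. Thus $\alpha\in U\otimes\R$, where $U\subset H^2(X,\Q)$ is the common kernel of all $g\in\mathfrak{g}$.

Now consider the derivation which multiplies $H^{p,q}(X)$ by $p-q$. It vanishes on $\cH(X)$. The space $\mathfrak{g}$ is defined by linear equations with rational coefficients, so this derivation lies in $\mathfrak{g}\otimes\C$. Therefore it vanishes on $U$, that is, $U\subset H^{1,1}(X)$. This shows that $\alpha\in\NS(X)$.
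\end{proof}

\begin{Prop}\label{prop-big-tr}
If $X$ is projective, every big class $\alpha\notin\NS(X)$ is strictly transcendental.
\end{Prop}
\begin{proof}
By the hard Lefschetz theorem and the Hodge index theorem, $H^{1,1}(X,\R)=\NS(X)\oplus\cH^\perp(X)$. Write $\alpha=\ell+\sigma$ accordingly, so that $\sigma\neq0$. We show that $\vol(\ell)>v$, where $v=\vol(\alpha)$. Fix an ample integral class $\kappa$ with $\ell\preceq\kappa$. The class $\sigma$ is primitive with respect to $\kappa$, so $b=-\sigma^2\cdot\kappa^{n-2}$ is positive.

Let $\omega=\alpha-[G]$ be an approximant with $\omega^n\geq v/2$, on a modification $X'$. Put $h=\omega-\sigma=\ell-[G]$. This class lies in $\NS(X')$ and has the same degree as $\omega$ on every curve, so it is ample. The positive log-concave sequence $a_i=h^{n-i}\cdot\omega^i$ has $a_0=a_1$, because $h^{n-1}\cdot\sigma=0$. Hence it is non-increasing. In particular $h^n\geq v/2$, and
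$$\omega^n\leq a_2=h^n+\sigma^2\cdot h^{n-2}\leq\vol(\ell)+\sigma^2\cdot h^{n-2}.$$

By Lemma \ref{lem-Morse}(1), $\kappa\preceq Ah$ with $A=2^{n+1}n\,\kappa^n/v$. A pseudo-effective class in $\NS(X')$ is a limit of effective real divisors. So $(Ah)^{n-2}-\kappa^{n-2}$ is a limit of classes of effective real $2$-cycles. On a resolution of any surface $S\subset X'$ the class $\sigma$ is orthogonal to an ample class, and hence $\sigma^2\cdot S\leq0$. It follows that $\sigma^2\cdot h^{n-2}\leq-A^{2-n}b$. Letting $\omega^n$ tend to $v$ we get $\vol(\ell)\geq v+A^{2-n}b$.
\end{proof}

\subsection{K\"ahler cones and Seshadri constants}
Recall that the {\it Seshadri constant} of a K\"ahler class $\alpha$ at the points $x_1,\dots,x_N$ is the supremum of the numbers $t$ for which $\alpha-t\sum E_j$ is nef.

\begin{proof}[Proof of Theorem \ref{THM-Kahler}]
A K\"ahler class has positive top self-intersection, so the condition $\sum t_j^n<\alpha^n$ is necessary. By Proposition \ref{prop-Kahler-tr} there are $\sigma\in\cH^\perp(X)$ and $0<c\leq1$ with $\vol(\alpha+\sigma)>(1+c)^n\alpha^n$. Theorem \ref{th-comparison}, with $\omega=\alpha$ and $\kappa$ a large multiple of $\alpha$, shows that the condition is sufficient. For the last statement take all the $t_j$ equal and let them tend to $(\alpha^n/N)^{1/n}$.
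\end{proof}

The following example shows that an upper bound on the $t_j$ is needed, even when $X$ is far from being algebraic.

\begin{Ex}
Let $X=T_1\times T_2$ be a product of very general two-dimensional complex tori, and let $\alpha_i$ be a K\"ahler class on $T_i$ with $\alpha_i^2=1$. Take $\alpha=a\alpha_1+\alpha_2$ and $N=1$. The translate of $T_1$ through the point shows that $\alpha-tE_1$ is not nef for $t>a$. But its top self-intersection $6a^2-t^4$ stays positive up to $t=(6a^2)^{1/4}$, which is larger than $a$ when $a$ is small.
\end{Ex}

\subsection{Volumes of big classes}
In this section we pass from K\"ahler classes to big classes by means of the Fujita approximation. This is possible because the number $\tau$ in the comparison theorem depends only on $n$, $A$ and $c$, and not on the manifold.

\begin{Th}\label{th-big}
Let $\alpha$ be a strictly transcendental big class. There are $\tau>0$ and a sequence of approximants $\omega_m$ of $\alpha$, with $\omega_m^n\to\vol(\alpha)$, such that for every $N$ and for very general points:
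\begin{enumerate}
\item The class $\omega_m-\sum t_jE_j$ is K\"ahler whenever $0<t_j\leq\tau$ and $\sum t_j^n<\omega_m^n$.
\item The formula \eqref{eq-main} holds for all $t_j\in[0,\tau]$.
\end{enumerate}
\end{Th}
\begin{proof}
1) Put $v=\vol(\alpha)$, and take $\sigma\in\cH^\perp(X)$ with $\vol(\alpha+\sigma)>v$. Choose a unit class $\kappa$ such that $\kappa-\alpha$ and $\kappa\pm\sigma$ are K\"ahler, and let $C$ be the constant from Lemma \ref{lem-Morse}. Since $\vol^{1/n}$ is concave, there is $b>0$ such that $\vol(\alpha-s\sigma)\leq v-bs$ for all small $s>0$. Fix such a number $s\leq1$ with $Cs\leq b/4$.

Let $\omega$ be any approximant with $\omega^n\geq\max\{v/2,\ v-bs/4\}$. Writing $\pm\sigma=(\kappa\pm\sigma)-\kappa$, we get from Lemma \ref{lem-Morse}(2)
$$\vol(\omega\pm s\sigma)\geq\omega^n\pm ns\,\omega^{n-1}\cdot\sigma-bs/4.$$
For the minus sign the left side is at most $v-bs$. This forces $ns\,\omega^{n-1}\cdot\sigma\geq bs/2$. The plus sign then gives
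$$\vol(\omega+s\sigma)\geq\omega^n+\frac{bs}{4}\geq\Big(1+\frac{bs}{4v}\Big)\omega^n.$$
So Theorem \ref{th-comparison} applies to $\omega$ and $s\sigma$, with $A=2^{n+1}n\,\kappa^n/v$ and with a number $c$ which does not depend on $\omega$. Let $\tau$ be the resulting number, and let $\omega_m$ be any sequence of such approximants with $\omega_m^n\to v$. The points have to satisfy only countably many conditions. Among them we include that the $x_j$ avoid the images of the exceptional loci of the modifications and of the divisors $G$ from Theorem \ref{th-Fujita}. This proves Part 1).

2) First we recall the orthogonality argument of \cite{BDPP}. The class $\alpha-\omega_m$ is the difference of the nef classes $\kappa$ and $\kappa-\alpha+\omega_m$, both of which are $\preceq\kappa$. For $0<\varepsilon\leq1$, Lemma \ref{lem-Morse}(2) gives
$$v\geq\vol\big(\omega_m+\varepsilon(\alpha-\omega_m)\big)\geq\omega_m^n+n\varepsilon\,\omega_m^{n-1}\cdot(\alpha-\omega_m)-C\varepsilon^2.$$
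Also $\omega_m^{n-1}\cdot(\alpha-\omega_m)\geq0$. Letting $m\to\infty$ and then $\varepsilon\to0$ we find that $\alpha\cdot\omega_m^{n-1}\to v$.

By continuity we can assume that all the $t_j$ are positive. Put $Z=\sum t_jE_j$ and $d=v-\sum t_j^n$, and suppose first that $d>0$. For large $m$ the class $P_m=\omega_m-Z$ is K\"ahler by Part 1), and $P_m^n\to d$. Since $P_m\preceq\alpha-Z$, we have $\vol(\alpha-Z)\geq d$. On the other hand
$$(\alpha-Z)\cdot P_m^{n-1}=\alpha\cdot\omega_m^{n-1}-\sum t_j^n\longrightarrow d,$$
and \eqref{eq-KT} gives $\vol(\alpha-Z)\leq d$.

If $d\leq0$, we can decrease the $t_j$ so that $d$ becomes an arbitrarily small positive number. By the monotonicity of the volume, $\vol(\alpha-Z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM-volume}]
Follows from Theorem \ref{th-big} and Propositions \ref{prop-Kahler-tr} and \ref{prop-big-tr}. (For a K\"ahler class it also follows directly from Theorem \ref{THM-Kahler} and the monotonicity of the volume.)
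\end{proof}

\subsection{Multipoint Newton-Okounkov bodies}
In this section we translate the volume formula into the language of convex bodies. The definition below combines the multipoint bodies of line bundles in \cite{Trusiani} with the valuations of currents in \cite{DRWXZ}.

Fix local coordinates $z$ centered at each point $x_j$. Order $\Z^n_{\geq0}$ first by the total degree $|u|=u_1+\dots+u_n$ and then lexicographically. For a non-zero holomorphic germ $g$ at $x_j$, let $v_j(g)$ be the smallest exponent in its Taylor series. Let $T$ be a K\"ahler current in $\alpha$ which has analytic singularities near each of the points. If its potential near $x_j$ is $c\log\sum_a|g_a|^2+O(1)$, we put $v_j(T)=c\min_av_j(g_a)$. The number $|v_j(T)|$ is the Lelong number of $T$ at $x_j$.

\begin{Def}\label{def-bodies}
For positive weights $t_1,\dots,t_N$, the {\it $j$-th multipoint Newton-Okounkov body} $\Delta_j$ of $\alpha$ is the closure of the set of vectors $v_j(T)$, where $T$ runs over the currents as above with
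$$\frac{|v_j(T)|}{t_j}<\frac{|v_i(T)|}{t_i}\qquad\text{for all }i\neq j.$$
\end{Def}

In view of Propositions \ref{prop-Kahler-tr} and \ref{prop-big-tr}, the following contains Theorem \ref{THM-bodies}.

\begin{Th}
Let $\alpha$ and $\tau$ be as in Theorem \ref{th-big}, and let the points be very general. If $0<t_j\leq\tau$ and $\sum t_j^n=\vol(\alpha)$, then for any choice of the coordinates
$$\Delta_j=\{u\in\R^n_{\geq0}\mid|u|\leq t_j\},\qquad j=1,\dots,N.$$
In particular $\vol(\alpha)=n!\sum_j\Vol(\Delta_j)$, where $\Vol$ is the Euclidean volume.
\end{Th}
\begin{proof}
Suppose that a current $T$ in Definition \ref{def-bodies} has $|v_j(T)|>t_j$. Then its Lelong number at every $x_i$ exceeds $t_i$, so the class $\alpha-\sum t_iE_i$ is big. But this class has volume zero by Theorem \ref{th-big}(2). Hence $\Delta_j$ is contained in the simplex.

Conversely, let $u\in\Q^n_{>0}$ with $|u|<t_j$. Choose $\rho<1$ with $|u|<\rho t_j$, and rational numbers $\nu_i$ with $\rho t_i<\nu_i<t_i$. By Theorem \ref{th-big}(1), for a suitable approximant $\omega_m=\alpha-[G]$ the class $\omega_m-\sum\nu_iE_i$ contains a K\"ahler form $\eta$. The push-forward of $\eta+\sum\nu_i[E_i]+[G]$ to $X$ is a K\"ahler current in $\alpha$. Its local potential near $x_i$ is $\nu_i\log|z|^2+O(1)$.

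On a small ball around $x_j$ replace this potential $\varphi$ by
$$\max\big\{\varphi,\ \log|z^u|^2+|z|^2-K\big\},$$
where $K$ is so large that nothing changes near the boundary of the ball. We obtain a K\"ahler current $T$ in $\alpha$. If $q$ is a common denominator of $\nu_j$ and the coordinates of $u$, then the potential of $T$ near $x_j$ is
$$\frac1q\log\Big(|z^{qu}|^2+\sum_{a=1}^n|z_a^{q\nu_j}|^2\Big)+O(1).$$
Since $|u|<\nu_j$, we have $v_j(T)=u$. Also $|u|/t_j<\rho<\nu_i/t_i$ for $i\neq j$. Thus $u\in\Delta_j$. Such vectors $u$ are dense in the simplex, which finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Biran99]{Biran} Biran, P. {\it A stability property of symplectic packing}. Invent. Math. 136 (1999), 123--155.

\bibitem[Boucksom02]{Boucksom} Boucksom, S. {\it On the volume of a line bundle}. Internat. J. Math. 13 (2002), 1043--1063.

\bibitem[Boucksom et al.13]{BDPP} Boucksom, S.; Demailly, J.-P.; P\u{a}un, M.; Peternell, T. {\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}. J. Algebraic Geom. 22 (2013), 201--248.

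\bibitem[Darvas et al.23]{DRWXZ} Darvas, T.; Reboulet, R.; Witt Nystr\"om, D.; Xia, M.; Zhang, K. {\it Transcendental Okounkov bodies}. arXiv:2309.07584.

\bibitem[Demailly92]{Demailly} Demailly, J.-P. {\it Regularization of closed positive currents and intersection theory}. J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[Demailly-Paun04]{DP} Demailly, J.-P.; P\u{a}un, M. {\it Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}. Ann. of Math. 159 (2004), 1247--1274.

\bibitem[Dinh-Nguyen06]{DN} Dinh, T.-C.; Nguy\^en, V.-A. {\it The mixed Hodge-Riemann bilinear relations for compact K\"ahler manifolds}. Geom. Funct. Anal. 16 (2006), 838--849.

\bibitem[Ein-Kuchle-Lazarsfeld95]{EKL} Ein, L.; K\"uchle, O.; Lazarsfeld, R. {\it Local positivity of ample line bundles}. J. Differential Geom. 42 (1995), 193--219.

\bibitem[Ein-Lazarsfeld93]{EL} Ein, L.; Lazarsfeld, R. {\it Seshadri constants on smooth surfaces}. Ast\'erisque 218 (1993), 177--186.

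\bibitem[Entov-Verbitsky14]{EV} Entov, M.; Verbitsky, M. {\it Unobstructed symplectic packing for tori and hyperk\"ahler manifolds}. arXiv:1412.7183.

\bibitem[Fujiki78]{Fujiki} Fujiki, A. {\it Closedness of the Douady spaces of compact K\"ahler spaces}. Publ. Res. Inst. Math. Sci. 14 (1978), 1--52.

\bibitem[Ito26]{Ito} Ito, A. {\it Nagata's conjecture and multipoint Seshadri constants via Newton-Okounkov bodies}. arXiv:2612.12634.

\bibitem[Kaveh-Khovanskii12]{KK} Kaveh, K.; Khovanskii, A. G. {\it Newton-Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}. Ann. of Math. 176 (2012), 925--978.

\bibitem[Kuchle96]{Kuchle} K\"uchle, O. {\it Multiple point Seshadri constants and the dimension of adjoint linear series}. Ann. Inst. Fourier 46 (1996), 63--71.

\bibitem[Lazarsfeld-Mustata09]{LM} Lazarsfeld, R.; Musta\c{t}\u{a}, M. {\it Convex bodies associated to linear series}. Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 783--835.

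\bibitem[Lehmann-Xiao17]{LX} Lehmann, B.; Xiao, J. {\it Correspondences between convex geometry and complex geometry}. \'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem[Li-Zhang-Zhang21]{LZZ} Li, C.; Zhang, C.; Zhang, X. {\it Mean curvature positivity and rational connectedness}. arXiv:2112.00488.

\bibitem[Nagata59]{Nagata} Nagata, M. {\it On the 14-th problem of Hilbert}. Amer. J. Math. 81 (1959), 766--772.

\bibitem[OpenAI26a]{OAIa} OpenAI. {\it Nagata's conjecture for plane curves}. Preprint, September 2026, github.com/openai/math.

\bibitem[OpenAI26b]{OAIb} OpenAI. {\it Maximal Seshadri constants on arbitrary polarized surfaces}. Preprint, September 2026, github.com/openai/math.

\bibitem[OpenAI26c]{OAIc} OpenAI. {\it Maximal multipoint Seshadri constants in higher dimensions}. Preprint, October 2026, github.com/openai/math.

\bibitem[Popovici16]{Popovici} Popovici, D. {\it Sufficient bigness criterion for differences of two nef classes}. Math. Ann. 364 (2016), 649--655.

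\bibitem[Tosatti26]{Tosatti} Tosatti, V. {\it Transcendental Morse inequality on K\"ahler manifolds}. arXiv:2608.30153.

\bibitem[Trusiani18]{Trusiani} Trusiani, A. {\it Multipoint Okounkov bodies}. arXiv:1804.02306.

\bibitem[WittNystrom19]{WN} Witt Nystr\"om, D. {\it Duality between the pseudoeffective and the movable cone on a projective manifold}. With an appendix by S. Boucksom. J. Amer. Math. Soc. 32 (2019), 675--689.

\bibitem[Xu94]{Xu} Xu, G. {\it Curves in $\PP^2$ and symplectic packings}. Math. Ann. 299 (1994), 609--613.

\end{thebibliography}
\end{document}
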